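\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Interior $C^2$ estimate and singular sets for $k$-Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the interior $C^2$ estimate for the $k$-Hessian equation can fail only along a generalised minimal set, of dimension at least $n-k+1$, on which the solution is affine. For positive right hand sides this characterises the singular set. For $k=2$ it gives a purely interior estimate for the degenerate equation: if the right hand side is real analytic, the only obstruction is a minimal hypersurface in its zero set.
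\end{abstract}

\maketitle

\section{Introduction}

Let $2\le k\le n$. We study the $k$-Hessian equation
\begin{equation}\label{eq}
\sigma_k(D^2u)=f\quad\mbox{in } B_R\subset\R^n,
\end{equation}
where $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues. We assume throughout that
\begin{equation}\label{hyp}
f\ge0,\qquad f^{1/(k-1)}\in C^{1,1}(\overline B_R).
\end{equation}
This is the condition of \cite{GTW} when $k=n$, and it holds for every positive $C^{1,1}$ function. Let $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$, regarded as a cone of vectors or of symmetric matrices. A continuous function is \emph{$k$-convex} if the Hessians of its mollifications lie in $\overline\Gamma_k$. By a \emph{solution} we mean a bounded $k$-convex viscosity solution.

For the Monge-Amp\`ere equation ($k=n$) with $f>0$, the obstruction to regularity is understood. A solution is regular where it is strictly convex, and its singular points lie on segments along which it is affine \cite{P,C90}. In dimension two there are no such segments \cite{A42,H59}, and Heinz's purely interior $C^2$ estimate follows. Liu \cite{Liu} made this mechanism quantitative, by bounding the Hessian in terms of the modulus of convexity and then bounding that modulus from below.

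For $k<n$ only the analytic half of this picture has been available. Chou and Wang \cite{CW} bounded $D^2u$ in $\{v>u\}$ whenever $v$ is $k$-convex and $v\le u$ on the boundary. This does not say what $u$ looks like when no such $v$ exists. For $k\ge3$, Urbas \cite{U90} constructed singular solutions modelled on Pogorelov's example, which degenerates along a subspace of dimension $n-k+1$. One would like to know whether every singularity is of this kind.

For $k=2$ and $f>0$ there are no singularities. This was proved in dimensions three and four in \cite{WY,SY}, and recently in all dimensions by Li and Wu \cite{LW}, with H\"older right hand sides treated in \cite{CZZ}. Earlier, Mooney had proved the strict $2$-convexity of convex solutions \cite{M21}, and had shown that a solution of $\sigma_2=1$ cannot touch a harmonic function on a minimal surface from below \cite{M25}. All these results need $f>0$.

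In this paper we identify the obstruction for every $k$, and we allow $f$ to vanish. The role of segments is played by the following sets. A nonempty relatively closed set $Z\subset B_R$ is a \emph{$k$-leaf} if there is no pair $z\in Z$, $\phi\in C^2$ such that
\[
\phi|_Z\mbox{ has a local maximum at }z\qquad\mbox{and}\qquad D^2\phi(z)\in\Gamma_k .
\]
A closed submanifold of dimension $n-k+1$ is a $k$-leaf exactly when it is minimal, and the notion is close to White's $(m,h)$ sets \cite{Wh}. A $k$-leaf reaches $\partial B_R$, and it has positive $\cH^{n-k+1}$ measure near each of its points (Lemma \ref{size}).

We write $p\in\partial u(x)$ if there are $x_j\to x$ and $p_j\to p$ with $u(x_j+y)\ge u(x_j)+p_j\cdot y-o(|y|)$ for each $j$. This is the gradient if $u\in C^1$, and the usual subdifferential if $u$ is convex. Our main result is the following alternative.

\begin{theorem}\label{main}
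Let $u$ be a solution of \eqref{eq}--\eqref{hyp} and let $x_0\in B_R$. Then at least one of the following holds.
\begin{itemize}
\item[$(i)$] There are $\rho,\eps,C>0$ such that every solution $\tilde u$ with $\sup_{B_R}|\tilde u-u|\le\eps$ satisfies $\|\tilde u\|_{C^{1,1}(B_\rho(x_0))}\le C$.
\item[$(ii)$] There are a $k$-leaf $Z\ni x_0$ and an affine function $\ell$ such that
\[
u=\ell\quad\mbox{and}\quad D\ell\in\partial u\qquad\mbox{on } Z.
\]
If $k=2$, then moreover $f=0$ on $Z$.
\end{itemize}
If $f(x_0)>0$, exactly one of $(i)$ and $(ii)$ holds.
\end{theorem}

Thus, for $f>0$, the singular set is the union of the $k$-leaves on which $u$ is affine. The statement that strict convexity is equivalent to regularity now takes the following form.

\begin{corollary}\label{fibre}
Let $u$ be a solution of \eqref{eq}--\eqref{hyp}. If
\begin{equation}\label{null}
\cH^{n-k+1}\big(\{x: p\in\partial u(x)\}\big)=0\quad\mbox{for every }p\in\R^n,
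\end{equation}
then $u\in C^{1,1}_{loc}(B_R)$. If $f>0$, then \eqref{null} holds if and only if $u\in C^2(B_R)$.
\end{corollary}

For $k=2$ we obtain an estimate of Heinz type for the degenerate equation, in all dimensions.

\begin{theorem}\label{quad}
Let $k=2$ and $0\le f\in C^{1,1}(\overline B_R)$. Assume either that $\cH^{n-1}(\{f=0\})=0$, or that $\{f=0\}$ is covered by countably many $C^2$ hypersurfaces and contains no piece of a minimal hypersurface. Then every solution of \eqref{eq} satisfies
\[
\|u\|_{C^{1,1}(B_{R/2})}\le C,
\]
where $C$ depends only on $n$, $R$, $f$ and $\sup_{B_R}|u|$.
\end{theorem}

Curved leaves do occur, so $Z$ cannot be replaced by an affine subspace.

\begin{theorem}\label{ex}
Let $\Sigma\ni0$ be a smooth minimal submanifold of dimension $n-k+1$, and let $f$ satisfy \eqref{hyp}. If $k=2$, assume that $f=0$ on $\Sigma$. Then for small $\rho$ there is a solution in $B_\rho$ which is not $C^{1,1}$ near any point of $\Sigma\cap B_\rho$.
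\end{theorem}

The zero set of a nontrivial real analytic function is covered by countably many smooth hypersurfaces. Hence, for real analytic $f\ge0$, \emph{all local solutions of $\sigma_2(D^2u)=f$ are locally $C^{1,1}$ if and only if $f$ vanishes on no piece of a minimal hypersurface}.

The proof starts from a Pogorelov type estimate in which the barrier $v$ only has to be a subsolution of the \emph{degenerate} linearised operators. If there is no such barrier, duality produces a degenerate diffusion, recorded as a measure, along which $u$ is harmonic. The main step is to show that $u$ is then affine along it. An inequality in $\Gamma_k$ (Lemma \ref{alg}) bounds the variation of $Du$ along the diffusion, but for Lipschitz functions it is exactly critical. We gain the missing small factor by averaging over many scales, using that the radial second derivative of $u$ is summable over scales. This is the logarithmic divergence behind the theorem of Aleksandrov and Heinz, as presented in \cite{Liu}.

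\section{Proof of theorems}

The estimate under a barrier is proved in \S\ref{s21}. The two tools for the main step are in \S\ref{s22} and \S\ref{s23}, and Theorem \ref{main} is proved in \S\ref{s24}. The remaining statements are derived in \S\ref{s25}.

Write $\Gamma=\Gamma_k$ and $a:M=\tr(aM)$. Eigenvalues are ordered $\lambda_1\ge\dots\ge\lambda_n$. We put $\lambda^-(M)=\max\{0,-\lambda_n\}$, and $(\lambda|i)$ is $\lambda$ with the $i$-th entry deleted. Let $F=F(M)=(\partial\sigma_k/\partial M_{ij})$, so that $F^{ii}=\sigma_{k-1}(\lambda|i)$ for diagonal $M$. We use the concavity of $\sigma_k^{1/k}$ and the following standard facts for $\lambda\in\Gamma$, see \cite{W09}:
\begin{gather}
|\lambda|\le\sigma_1,\quad (\lambda|i)\in\Gamma_{k-1},\quad \lambda_k+\dots+\lambda_n>0,\quad 0<F^{11}\le\dots\le F^{nn},\label{f1}\\
\sigma_{k-1}\ge\lambda_1\cdots\lambda_{k-1},\qquad \sigma_{k-1}\ge c\,\sigma_1^{1/(k-1)}\sigma_k^{(k-2)/(k-1)}.\label{f2}
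\end{gather}

The function $g=f^{1/(k-1)}$ satisfies $|Dg|^2\le Cg$ on smaller balls. There $f^{1/k}$ is Lipschitz, and where $f>0$,
\begin{equation}\label{fder}
f+|Df|+|D^2f|+|Df|^2/f\le Cf^{(k-2)/(k-1)}.
\end{equation}
By \cite{CNS}, the Dirichlet problem in a ball with smooth data and smooth positive right hand side has a smooth $k$-convex solution. By comparison, on each smaller ball a solution of \eqref{eq} is therefore a uniform limit of smooth solutions, whose right hand sides are positive and satisfy \eqref{hyp} uniformly. The interior gradient estimate \cite{T97,CW} bounds $|Du|$ on smaller balls in terms of $\sup|u|$ and $\|f^{1/k}\|_{C^{0,1}}$. In particular, solutions are locally Lipschitz.

\subsection{Interior $C^2$ estimate}\label{s21}

Let $\Gamma^*=\{a: a:M\ge0\mbox{ for all }M\in\Gamma\}$. It consists of nonnegative matrices, and it contains $F(M)$ for all $M\in\Gamma$. Define the compact set
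\[
\cA=\{a\in\Gamma^*:\ \tr a=1,\ \det a=0\}.
\]
Let $D=B_{R'}$ with $R'<R$. A \emph{barrier} for $u$ at $x_0\in D$ is a function $v\in C^2(\R^n)$ such that
\begin{equation}\label{bar}
a:D^2v(x)>0\ \mbox{ for all }(x,a)\in\overline D\times\cA,\qquad v<u\ \mbox{ on }\partial D,
\end{equation}
and $v(x_0)>u(x_0)$. The computation below follows \cite{CW,SUW}. The weakened condition on $v$ is in the spirit of the subsolutions of \cite{G14,Sz}.

\begin{lemma}\label{pog}
If $u$ is a solution and $v$ satisfies \eqref{bar}, then $(v-u)^4|D^2u|\le C$ in $D\cap\{v>u\}$. The constant depends only on $n,R,R',f,v$ and an upper bound for $\sup|u|$.
\end{lemma}

\begin{proof}
By approximation we may assume that $u$ is smooth and $f>0$. Let $|Du|\le b$ in $D$, and put $\gamma=1/(8b^2)$ and $\zeta=v-u$. Maximise
\[
\log u_{\xi\xi}+4\log\zeta+\tfrac\gamma2|Du|^2
\]
over $x\in D\cap\{\zeta>0\}$ and $|\xi|=1$. At the maximum point we may assume that $D^2u$ is diagonal and $\xi=e_1$. It suffices to bound $\zeta\lambda_1$ there.

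Put $t_i=u_{11i}/\lambda_1$, $\cF=\sum F^{ii}$ and $Q=\sum F^{ii}\lambda_i^2$. Then
\begin{equation}\label{crit}
t_i+4\zeta_i/\zeta+\gamma u_i\lambda_i=0,
\end{equation}
\begin{equation}\label{second}
0\ge\sum_i F^{ii}\Big(\frac{u_{11ii}}{\lambda_1}-t_i^2-\frac{4\zeta_i^2}{\zeta^2}\Big)+\frac4\zeta\Big(\sum_iF^{ii}v_{ii}-kf\Big)+\gamma Q+\gamma Du\cdot Df.
\end{equation}
Differentiating \eqref{eq} twice and using concavity, we get
\[
\sum_iF^{ii}u_{11ii}\ge f_{11}-\frac{f_1^2}{f}+2\sum_{i\ge2}\sigma_{k-2}(\lambda|1i)\,u_{11i}^2 .
\]
By \eqref{f2}, every quantity in \eqref{fder} is at most $C\lambda_1^{-1/(k-1)}\cF$.

Let $I=\{i:|\lambda_i|\le\lambda_1/10,\ F^{ii}\ge10F^{11}\}$. Since $(\lambda_1-\lambda_i)\sigma_{k-2}(\lambda|1i)=F^{ii}-F^{11}$, for $i\in I$ we have $2\lambda_1\sigma_{k-2}(\lambda|1i)\ge\frac32F^{ii}$. For these indices \eqref{crit} gives
\[
t_i^2+4\zeta_i^2/\zeta^2\le\tfrac32t_i^2+\tfrac\gamma4\lambda_i^2.
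\]
For $i\notin I$ we have $F^{ii}\lambda_1^2\le100Q$, and \eqref{crit} gives
\[
t_i^2+4\zeta_i^2/\zeta^2\le C\zeta^{-2}+\tfrac\gamma4\lambda_i^2 .
\]

By \eqref{bar} and compactness, there is $c>0$ such that $a:D^2v\ge c-C\lambda_{\min}(a)$ in $\overline D$ for all $a\in\Gamma^*$ of trace one. Hence $\sum F^{ii}v_{ii}\ge c\cF-CF^{11}\ge c\cF-CQ/\lambda_1^2$. As $\zeta$ is bounded, \eqref{second} yields, when $\lambda_1\ge1$,
\[
0\ge\Big(\frac{3\gamma}4-\frac{C}{\zeta^2\lambda_1^2}\Big)Q+\frac{\cF}{\zeta}\Big(4c-C\lambda_1^{-1/(k-1)}\Big).
\]
This is impossible if $\zeta\lambda_1$ is large.
\end{proof}

\subsection{An inequality in $\Gamma_k$}\label{s22}

In this subsection constants depend only on $n$. The point of \eqref{alg1} below is that it does not involve the largest eigenvalue of $M$.

\begin{lemma}\label{alg}
Let $M\in\overline\Gamma$ and $a\in\Gamma^*$, and let $\xi,\eta$ be unit vectors. If $\Lambda\ge\max\{\lambda^-(M),M(\xi,\xi),M(\eta,\eta)\}$, then
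\begin{equation}\label{alg1}
|a^{1/2}M\xi|^2\le C\Lambda\big(a:M+\Lambda\,a(\eta,\eta)\big).
\end{equation}
If $a\in\cA$, then
\begin{equation}\label{alg2}
|a^{1/2}M|+\lambda^-(M)\le C(\tr M)^{1/2}(a:M)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that if $\lambda\in\Gamma$, $\lambda_n\ge-1$ and $\lambda_i\le1$, then
\begin{equation}\label{step1}
\sum_jF^{jj}\lambda_j^2\le(\sigma_1+C)\sigma_k+CF^{ii}.
\end{equation}
Let $\kappa=(\lambda|i)\in\Gamma_{k-1}$, in decreasing order, and let $s_j=\sigma_j(\kappa)$. The left side of \eqref{step1} equals $\sigma_1\sigma_k-(k+1)(s_{k+1}+\lambda_is_k)$. Also $F^{ii}=s_{k-1}$ and $|s_k|\le\sigma_k+s_{k-1}$. So it is enough to prove
\begin{equation}\label{sk}
-s_{k+1}\le C(s_{k-1}+|s_k|).
\end{equation}
We may assume $n\ge k+2$, since otherwise $s_{k+1}=0$.

Suppose first that $\kappa_{k-1}\ge C_1$, a large constant, and put $P=\kappa_1\cdots\kappa_{k-1}$. Every negative monomial in $s_j$ has a factor in $[-1,0)$. Therefore
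\[
s_{k-1}\ge P/2,\qquad s_k\ge P(\kappa_k-C),\qquad s_{k+1}\ge-CP\max\{\kappa_k,1\},
\]
and \eqref{sk} follows.

Suppose next that $\kappa_{k-1}<C_1$. By \eqref{f1} and \eqref{f2} in $\Gamma_{k-1}$ (or directly, if $k=2$),
\[
s_{k-1}+|s_k|\le C\kappa_1\cdots\kappa_{k-2}\le Cs_{k-2}.
\]
As in \cite{Ros}, consider the cubic $\partial_t^{n-k-2}\partial_{t'}^{k-2}\prod_j(t+\kappa_jt')$ at $t'=1$. Its coefficients are fixed positive multiples of $s_{k-2},s_{k-1},s_k,s_{k+1}$, and its roots are real by Rolle's theorem. The sum $S$ of the squares of the roots satisfies $S\le C(s_{k-1}+|s_k|)/s_{k-2}\le C$. Hence $|s_{k+1}|\le Cs_{k-2}S^{3/2}\le Cs_{k-2}S$, which gives \eqref{sk}.

\emph{Step 2.} By continuity and scaling, assume that $M\in\Gamma$ and $\Lambda=1$. For a large constant $C_0$ and $0\le t\le t_0=1/C_0$, put
\[
M_t=M(I+tM)^{-1},\qquad N=M_t+C_0t\,\eta\otimes\eta .
\]
Then $N\ge-2I$ and $N(\eta,\eta)\le2$. So the projection of $\eta$ onto the eigenspaces of $N$ with eigenvalues at most $6$ has squared length at least $1/2$. As long as $N\in\Gamma$, \eqref{step1} applied to $N/6$ gives, with $F=F(N)$,
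\[
F:N^2\le(\tr N+C)\sigma_k(N)+CF(\eta,\eta).
\]
Moreover $\frac{d}{dt}N=-M_t^2+C_0\,\eta\otimes\eta\ge-2N^2+(C_0-2)\,\eta\otimes\eta$. For large $C_0$ it follows that
\[
\tfrac d{dt}\sigma_k(N)\ge-2(\tr N+C)\,\sigma_k(N).
\]
Thus $N$ stays in $\Gamma$, and $a:N\ge0$ at $t=t_0$. Since $M-M_t=tM^2(I+tM)^{-1}$, in an eigenbasis of $M$ this implies
\[
\sum_i\frac{a_{ii}\lambda_i^2}{1+|\lambda_i|}\le C\big(a:M+a(\eta,\eta)\big).
\]
We also have $|a^{1/2}M\xi|\le\sum\sqrt{a_{ii}}\,|\lambda_i\xi_i|$ and $\sum(1+|\lambda_i|)\xi_i^2\le4$. The Cauchy--Schwarz inequality now gives \eqref{alg1}.

\emph{Step 3.} If $a\in\cA$, take $\eta\in\ker a$ and $\Lambda=\tr M$ in \eqref{alg1}. This bounds $|a^{1/2}M|$. Next, $M^2\ge\lambda_k^2\Pi$ for an orthogonal projection $\Pi$ of rank $k$, and $a:\Pi\ge c$ because $\Pi$ lies in the open cone $\Gamma$. Hence $\lambda^-(M)\le n\lambda_k\le C|a^{1/2}M|$.
\end{proof}

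The Hessian of a Lipschitz $k$-convex function is a measure with values in $\overline\Gamma$, and $\Delta u(B_r)\le Cr^{n-1}$ if $|Du|\le1$. Both sides of \eqref{alg2} are homogeneous of degree one. So for such $u$ and a constant matrix $a\in\cA$,
\begin{equation}\label{meas}
\big(|a^{1/2}D^2u|+\lambda^-(D^2u)\big)(B_r)\le Cr^{\frac{n-1}2}\big((a:D^2u)(B_r)\big)^{1/2}.
\end{equation}

\subsection{Averaging over scales}\label{s23}

Let $A=\{\frac12<|y|<2\}$. A \emph{kernel} is a function $\theta\in C_c^\infty(A)$ with $\theta\ge0$ and $\int\theta=1$. Constants may depend on $\theta$. We first improve \eqref{meas} at scales where $u$ is almost a cone.

\begin{lemma}\label{one}
For every $\delta>0$ there is $\delta'>0$ with the following property. Let $u$ be smooth and $k$-convex in $\overline B_2$ with $|Du|\le1$, and let $a\in\cA$. If
\[
\tau:=\int_{B_2}a:D^2u\le\delta',\qquad\int_A\big(D^2u(y)(y,y)\big)^+dy\le\delta',
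\]
then $\big|\int\theta(y)\,a^{1/2}D^2u(y)\,y\,dy\big|\le\delta\sqrt\tau$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $u_j,a_j$ with $\delta'\to0$, and write $M_j=D^2u_j$. By \eqref{meas}, $\tau_j>0$ and
\begin{equation}\label{bv}
\int_{B_2}\big(|a_j^{1/2}M_j|+\lambda^-(M_j)\big)\le C\sqrt{\tau_j}.
\end{equation}
After subtracting constants and passing to a subsequence, $w_j=\tau_j^{-1/2}a_j^{1/2}Du_j$ converges in $L^1(B_2)$ to some $w$.

We may also assume that each eigenvalue of $a_j/\tau_j$ either stays bounded or tends to infinity. Let $\Pi_j$ be the projection onto the eigenspaces of the bounded ones. Since $\det a_j=0$, we may assume that $\Pi_j\to\Pi\ne0$. By \eqref{bv},
\begin{equation}\label{hsmall}
\int_{B_2}|M_j(I-\Pi_j)|\to0 .
\end{equation}

Fix a compact set $K\subset A\setminus\ker\Pi$. For $y\in K$ and large $j$, apply \eqref{alg1} with $\xi=y/|y|$, $\eta=\Pi_jy/|\Pi_jy|$ and
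\[
\Lambda_j=\lambda^-(M_j)+C_K\big(M_j(y,y)^++|M_j(I-\Pi_j)|\big).
\]
We have $a_j(\eta,\eta)\le C\tau_j$. Also $\int_K\Lambda_j\to0$, by \eqref{bv}, \eqref{hsmall} and the hypothesis. Therefore
\[
\int_K|a_j^{1/2}M_jy|\le C\Big(\tau_j\int_K\Lambda_j\Big)^{1/2}+C\sqrt{\tau_j}\int_K\Lambda_j=o(\sqrt{\tau_j}).
\]
This says that $y\cdot Dw=0$ in $A\setminus\ker\Pi$. The excluded set is a null union of rays, so $w$ is homogeneous of degree zero a.e.\ in $A$. Consequently
\[
\tau_j^{-1/2}\int\theta\,a_j^{1/2}M_jy=-\int w_j\Div(y\theta)\to-\int w\Div(y\theta)=0,
\]
which is a contradiction.
\end{proof}

For a kernel $\theta$, radii $r_0<r_1$ and $J=\log(r_1/r_0)$, define the smooth functions
\begin{equation}\label{defh}
u_r(x)=\int u(x+ry)\theta(y)\,dy,\qquad h=\frac1J\int_{r_0}^{r_1}\partial_ru_r\,\frac{dr}r .
\end{equation}
One may think of $h$ as an averaged directional derivative of $u$.

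\begin{lemma}\label{multi}
Let $u$ be $k$-convex with $|Du|\le1$ in $B_{3r_1}(x)$, and let $a\in\cA$. For every $\delta>0$,
\[
|a^{1/2}Dh(x)|^2\le\Big(\delta+\frac{C_\delta}{\sqrt J}\Big)^2\,\frac TJ,\qquad T:=\int_{r_0}^{r_1}\frac{(a:D^2u)(\overline B_{2r}(x))}{r^{n+2}}\,dr .
\]
\end{lemma}

\begin{proof}
By mollification we may assume that $u$ is smooth. Let $\tau(r)$ and $s(r)$ be the two integrals in Lemma \ref{one} for the function $y\mapsto u(x+ry)/r$, so that $T=\int_{r_0}^{r_1}\tau\,r^{-3}dr$. Put
\[
m(r)=|a^{1/2}D\partial_ru_r(x)|=\Big|\int\theta(y)\,a^{1/2}D^2u(x+ry)\,y\,dy\Big|.
\]
We must show that $\int_{r_0}^{r_1}m\,dr/r\le(\delta\sqrt J+C_\delta)\sqrt T$. We have $m\le C/r$, and $m\le C\sqrt\tau/r$ by \eqref{meas}. In particular we may assume $T>0$.

By the first bound, the scales $r\ge T^{-1/2}$ contribute at most $C\sqrt T$. Let $I$ be the interval of the remaining scales. Then
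\[
\int_I\sqrt\tau\,\frac{dr}r\le\Big(\int_Ir\,dr\Big)^{1/2}\sqrt T\le1 .
\]
Next,
\[
r\int_AD^2u(x+ry)(y,y)\,dy=r\frac d{dr}\int_ADu(x+ry)\cdot y\,dy
\]
has bounded integral over $I$ with respect to $dr/r$. By \eqref{meas}, the negative part of the integrand on the left contributes at most $C\sqrt\tau$. Hence $\int_Is\,dr/r\le C$.

It follows that the scales in $I$ where $\tau>\delta'$ or $s>\delta'$ have $dr/r$ measure at most $C_\delta$. By the Cauchy--Schwarz inequality they contribute at most $C_\delta\sqrt T$. At all other scales in $I$, Lemma \ref{one} gives $m\le\delta\sqrt\tau/r$, and these contribute at most $\delta\sqrt{JT}$.
\end{proof}

\subsection{Points without a barrier}\label{s24}

In this subsection $u$ is $k$-convex and Lipschitz in a neighbourhood of $\overline D$. The equation is used only in Lemma \ref{zero} and in the final proof. We begin with a Hahn--Banach argument, of a kind familiar from pluripotential theory \cite{DS,HL}.

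\begin{lemma}\label{dual}
Suppose that $u$ has no barrier at $x_0\in D$. Then there are a finite measure $\mu\ge0$ on $\overline D\times\cA$ and a probability measure $\omega$ on $\partial D$ such that $\int u\,d\omega\le u(x_0)$ and
\begin{equation}\label{ito}
\int a:D^2\phi(x)\,d\mu(x,a)=\int\phi\,d\omega-\phi(x_0)\quad\mbox{for all }\phi\in C^2 .
\end{equation}
For small $r$,
\begin{equation}\label{drift}
\int(a:D^2u)(\overline B_r(x))\,d\mu\le Cr^{n+1},\qquad 0\le\int a:D^2u_r\,d\mu\le Cr .
\end{equation}
Let $Z(\mu)$ be the intersection of $D$ with the support of the first marginal of $\mu$. Then $Z(\mu)$ is a $k$-leaf in $D$ containing $x_0$, and $u$ has no barrier at any of its points.
\end{lemma}

\begin{proof}
The triples $\big(a:D^2v,\ (u-v)|_{\partial D},\ v(x_0)-u(x_0)\big)$ with $v\in C^2$ form an affine subspace of $C(\overline D\times\cA)\times C(\partial D)\times\R$. It misses the open cone of positive triples. Hence there is a nonzero nonnegative triple $(\mu,\omega,c)$ such that
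\[
\int a:D^2v\,d\mu+\int(u-v)\,d\omega+c\big(v(x_0)-u(x_0)\big)\le0\quad\mbox{for all }v .
\]
The part linear in $v$ must vanish. Taking $v=1$ shows that $c$ is the mass of $\omega$, and taking $v=|x|^2$ then shows that $c\ne0$. Normalising $c=1$ gives \eqref{ito} and $\int u\,d\omega\le u(x_0)$.

Apply \eqref{ito} to any mollification of $u$ at scale $r$. The right side is at most $Cr$, because $u$ is Lipschitz. This gives \eqref{drift}. Testing \eqref{ito} with a bump function at $x_0$ shows that $x_0\in Z(\mu)$.

Let $v$ satisfy \eqref{bar}. For small $r$, the function $\phi=((v-u_r)^+)^3$ vanishes on $\partial D$, so \eqref{ito} gives
\[
\int((v-u_r)^+)^2\,a:D^2(v-u_r)\,d\mu\le0 .
\]
Letting $r\to0$ and using \eqref{drift}, we find that $v\le u$ on $Z(\mu)$. So $v$ is not a barrier at any point of $Z(\mu)$.

Finally, suppose that $v|_{Z(\mu)}$ has a local maximum at $z$ and $D^2v(z)\in\Gamma$. After perturbing $v$ and adding a constant, there is a ball $B\Subset D$ centred at $z$ such that $D^2v\in\Gamma$ in $\overline B$, $v(z)>0$, and $v<0$ on $Z(\mu)\cap\partial B$. Choose $0\le\phi\in C^2_c(B)$ equal to $(v^+)^3$ near $Z(\mu)\cap\overline B$. Then the left side of \eqref{ito} is positive and the right side is not, a contradiction.
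\end{proof}

Call $x$ a \emph{convex point} if $(u(x+ry)-u(x))/r$ converges locally uniformly, as $r\to0$, to a convex function $U_x(y)$. The limit is positively homogeneous of degree one. At a convex point, an integration by parts gives
\begin{equation}\label{limq}
\partial_ru_r(x)\to\int U_x\,\theta\,dy\qquad(r\to0).
\end{equation}

\begin{lemma}\label{blow}
For $\mu$-a.e.\ $(x,a)$, the point $x$ is convex and $a^{1/2}DU_x$ is constant.
\end{lemma}

\begin{proof}
By \eqref{drift}, $\sum_j2^{j(n+1/2)}(a:D^2u)(\overline B_{2^{-j}}(x))$ has finite $\mu$-integral. So for a.e.\ $(x,a)$ we have $(a:D^2u)(B_r(x))\le C_xr^{n+1/2}$ for all small $r$. By \eqref{meas},
\begin{equation}\label{decay}
\big(|a^{1/2}D^2u|+\lambda^-(D^2u)\big)(B_r(x))\le C_xr^{n-1/4}.
\end{equation}
Hence $\partial_r^2u_r(x)\ge-C_xr^{-1/4}$ for every kernel. Since $\partial_ru_r(x)$ is bounded, it converges as $r\to0$, and so does $(u_r(x)-u(x))/r$. The functions $(u(x+ry)-u(x))/r$ are uniformly Lipschitz, so they converge uniformly on $A$, and by scaling on all compact sets. Rescaling \eqref{decay} shows that the limit is convex and that $a^{1/2}D^2U_x=0$.
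\end{proof}

We come to the main step.

\begin{lemma}\label{affine}
In Lemma \ref{dual}, suppose that $x_0$ is a convex point. Choose $p$ with $U_{x_0}(y)\ge p\cdot y$ for all $y$. Then
\[
u(x)=u(x_0)+p\cdot(x-x_0)\quad\mbox{and}\quad p\in\partial u(x)\qquad\mbox{for all }x\in Z(\mu).
\]
\end{lemma}

\begin{proof}
By \eqref{ito} we may subtract an affine function from $u$. After also multiplying by a constant, we may assume that $u(x_0)=0$, $p=0$ and $|Du|\le1$.

\emph{Step 1.} Let $\phi_j$ be smooth and uniformly bounded on $\overline D$. We claim that if
\begin{equation}\label{cond}
\int|a^{1/2}D\phi_j|^2d\mu\to0,\qquad\int(a:D^2\phi_j)^-d\mu\to0,\qquad\phi_j(x_0)\to t,
\end{equation}
then $(\phi_j-t)^-\to0$ in $\mu$-measure.

Put $\psi(s)=-((s-t)^-)^3$, which is nonpositive and nondecreasing, and $\chi=R^2-|x|^2/2>0$. Since $\tr a=1$,
\begin{align*}
a:D^2\big(\chi\psi(\phi_j)\big)={}&-\psi(\phi_j)+\chi\psi'\,a:D^2\phi_j\\
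&+2\psi'\,a(D\chi,D\phi_j)+\chi\psi''\,|a^{1/2}D\phi_j|^2 .
\end{align*}
By \eqref{ito}, the integral of the left side is at most $-\chi\psi(\phi_j)(x_0)=o(1)$. By \eqref{cond}, the integrals of the last three terms are at least $-o(1)$. Hence $\int|\psi(\phi_j)|\,d\mu\to0$, as claimed.

\emph{Step 2.} Fix a kernel $\theta$. Let $h_j$ be the function $h$ of \eqref{defh} with $r_1=1/j$ and $J=j$. These functions are uniformly bounded. By \eqref{drift}, the quantity $T$ of Lemma \ref{multi} satisfies $\int T\,d\mu\le CJ$. Therefore
\[
\limsup_{j\to\infty}\int|a^{1/2}Dh_j|^2d\mu\le C\delta^2\quad\mbox{for every }\delta>0 .
\]
Integrating by parts in $r$, we have
\[
h_j=\frac1J\Big(\frac{u_{r_1}}{r_1}-\frac{u_{r_0}}{r_0}+\int_{r_0}^{r_1}\frac{u_r}{r^2}\,dr\Big).
\]
All $u_r$ are $k$-convex, so \eqref{drift} gives
\[
\int(a:D^2h_j)^-d\mu\le\frac1{Jr_0}\int a:D^2u_{r_0}\,d\mu\le\frac CJ\to0 .
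\]
By \eqref{limq}, $h_j(x)\to\int U_x\theta$ at every convex point $x$. Step 1 and Lemma \ref{blow} now yield
\[
\int U_x\theta\ge\int U_{x_0}\theta\ge0\quad\mbox{for $\mu$-a.e.\ }x .
\]
Using a countable dense family of kernels, we conclude that $U_x\ge0$ for $\mu$-a.e.\ $x$. Thus $0\in\partial u(x)$ on a dense subset of $Z(\mu)$, and hence on all of $Z(\mu)$.

\emph{Step 3.} For a.e.\ $(x,a)$, Lemma \ref{blow} shows that $U_x$ is linear on the range of $a$. Being nonnegative it vanishes there, so the constant $a^{1/2}DU_x$ is zero. Hence $a^{1/2}Du_r(x)\to0$ as $r\to0$, boundedly and $\mu$-a.e. Together with \eqref{drift}, this shows that both $u_r$ and $-u_r$ satisfy \eqref{cond} with $t=0$. So $u=0$ a.e., and by continuity $u=0$ on $Z(\mu)$.
\end{proof}

\begin{lemma}\label{zero}
If $k=2$ and $u$ is a solution of \eqref{eq}, then $f=0$ on $Z(\mu)$.
\end{lemma}

\begin{proof}
Here $\overline\Gamma=\{|M|\le\tr M\}$, and a matrix $a$ of trace one lies in $\Gamma^*$ exactly when $|a|^2\le1/(n-1)$. So every $a\in\cA$ has the form $(I-\nu\otimes\nu)/(n-1)$ with $|\nu|=1$. For $M\in\overline\Gamma$,
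\begin{equation}\label{s2}
2\sigma_2(M)\le(\tr M)^2-M(\nu,\nu)^2\le2(n-1)(a:M)\tr M .
\end{equation}

Take $(x,a)$ as in Lemma \ref{blow}. By \eqref{drift} and Fatou's lemma we may also assume that
\[
\liminf_{r\to0}r^{-n-1}(a:D^2u)(\overline B_{2r}(x))<\infty .
\]
The function $U_x$ is linear on $\{y\cdot\nu>0\}$. Choose a kernel supported in this half space. Then $r\Delta u_r(x)\to\int U_x\Delta\theta=0$, while $r^{-1}a:D^2u_r(x)$ is bounded along a sequence $r\to0$. By \eqref{s2}, $\sigma_2(D^2u_r(x))\to0$ along this sequence. By concavity, $\sigma_2(D^2u_r)^{1/2}\ge(f^{1/2})_r$. Hence $f(x)=0$ for $\mu$-a.e.\ $x$, and so on $Z(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A barrier for $u$ at $x_0$ is also a barrier for all solutions uniformly close to $u$. So if $(i)$ fails, Lemma \ref{pog} shows that $u$ has no barrier at $x_0$ in any of the balls $D_j=B_{R_j}$, where $|x_0|<R_j\uparrow R$.

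By Lemmas \ref{dual} and \ref{blow}, there is a convex point $x_j\in D_j$ with $|x_j-x_0|<1/j$ at which $u$ has no barrier in $D_j$. Apply Lemmas \ref{dual}, \ref{affine} and \ref{zero} at $x_j$. We obtain a $k$-leaf $Z_j\ni x_j$ in $D_j$ and an affine function $\ell_j$ such that $u=\ell_j$ and $D\ell_j\in\partial u$ on $Z_j$. If $k=2$, also $f=0$ on $Z_j$. As $u$ is Lipschitz near $x_0$, we may assume that $\ell_j\to\ell$. Put
\[
Z=\{x\in B_R:\ \liminf_{j\to\infty}\dist(x,Z_j)=0\}.
\]
This set is relatively closed and contains $x_0$. The graph of $\partial u$ is closed, so the properties in $(ii)$ pass to the limit.

It remains to check that $Z$ is a $k$-leaf. Suppose that $\phi|_Z$ has a local maximum at $z$ with $D^2\phi(z)\in\Gamma$. We may assume that the maximum is strict. Then, along a subsequence, $\phi|_{Z_j}$ has local maxima at points tending to $z$, which is impossible. This proves $(ii)$.

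Finally, let $f(x_0)>0$ and suppose that $(i)$ holds. Near $x_0$ the Hessian of $u$ stays in a compact subset of $\Gamma$. By the Evans--Krylov and Schauder theory for concave uniformly elliptic equations \cite{CC}, $u$ is $C^2$ near $x_0$, and $D^2u(x_0)\in\Gamma$. So $u-\ell$ cannot be constant on a $k$-leaf through $x_0$.
\end{proof}

\subsection{Leaves and minimal submanifolds}\label{s25}

\begin{lemma}\label{size}
If $Z$ is a $k$-leaf and $z_0\in Z$, then $\cH^{n-k+1}(Z\cap B_\rho(z_0))>0$ for all $\rho>0$.
\end{lemma}

\begin{proof}
We may assume that $\rho$ is small. Consider the convex function
\[
G(y)=\max\{y\cdot z-\tfrac12|z|^2:\ z\in Z\cap\overline B_\rho(z_0)\},\qquad y\in B_{\rho/2}(z_0).
\]
Let $y$ be a point of twice differentiability. Then $z=DG(y)$ is the point of $Z$ nearest to $y$, and $z\in B_\rho(z_0)$. Put $B=D^2G(y)+\eps I$. For $z'\in Z$ near $z$ and $\xi=B^{-1}(z'-z)$,
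\[
(y+\xi)\cdot z'-\tfrac12|z'|^2\le G(y+\xi)\le G(y)+z\cdot\xi+\tfrac12B(\xi,\xi).
\]
Thus $y\cdot z'-\frac12|z'|^2+\frac12B^{-1}(z'-z,z'-z)$, as a function of $z'\in Z$, has a local maximum at $z$. So $B^{-1}-I\notin\Gamma$ for every $\eps>0$. This forces $\dim\ker D^2G(y)\le k-1$.

Hence $D^2G$ has rank at least $m=n-k+1$ almost everywhere. After relabelling the coordinates, its leading $m\times m$ minor is nonzero on a set of positive measure. By the area formula, the map $y\mapsto(G_1,\dots,G_m,y_{m+1},\dots,y_n)$ sends this set onto a set of positive measure. Therefore the projection of $Z\cap B_\rho(z_0)$ to $\R^m$ has positive measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fibre}]
By Lemma \ref{size}, \eqref{null} excludes alternative $(ii)$. So $u\in C^{1,1}_{loc}$, and $u\in C^2$ if $f>0$. Conversely, if $u\in C^2$ and $f>0$, then $D^2u$ has rank at least $k$. Each fibre of $Du$ then lies locally in a $C^1$ submanifold of dimension $n-k$.
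\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
Suppose that the estimate fails along a uniformly bounded sequence of solutions. By the gradient estimate, a subsequence converges uniformly in $B_{3R/4}$ to a solution, for which $(i)$ fails at some point. By Theorem \ref{main}, $\{f=0\}$ contains a $2$-leaf $Z$ of $B_{3R/4}$. Lemma \ref{size} rules this out under the first assumption.

Under the second assumption, Baire's theorem gives a ball in which $Z$ is nonempty and lies in a $C^2$ graph $S=\{x_n=\psi(x')\}$. We work in this ball. Suppose that $\phi|_Z$ has a local maximum at $z$. Then
\begin{equation}\label{trace}
\tr_{T_zS}D^2\phi(z)\le0,
\end{equation}
since otherwise the Hessian of $\phi+\Lambda(x_n-\psi)^2$ at $z$ would lie in $\Gamma_2$ for large $\Lambda$. Taking $\phi=\pm(x_n-\psi)$ shows that the mean curvature of $S$ vanishes on $Z$.

If $Z$ were not open in $S$, there would be a small open ball in $\R^{n-1}$, with centre $y'$, which misses the projection of $Z$ and touches it at a boundary point. Then $\phi=e^{-\Lambda|x'-y'|^2}$ would violate \eqref{trace} for large $\Lambda$. Hence $Z$ contains a piece of a minimal hypersurface, contrary to the assumption.
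\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
We use a subsolution of Pogorelov's form \cite{P,U90}. Let $d=\dist(\cdot,\Sigma)$, and put $\beta=2-2/k$ if $k\ge3$ and $\beta=3/2$ if $k=2$. Consider
\[
w=d^\beta(1+\Lambda|x|^2)\quad\mbox{in }B_\rho,\qquad \Lambda\ge1,\quad\Lambda\rho\le1 .
\]
At a point off $\Sigma$, let $T$ and $N$ be the tangent and normal spaces at the nearest point of $\Sigma$, and let $\Pi_N$ be the projection onto $N$. Then $D^2(d^2/2)=\Pi_N+dE_0$, where $E_0$ is bounded and acts on $T$. By minimality, $\tr E_0=O(d)$. Since $Dd\in N$, it follows that
\[
d^{2-\beta}D^2w=B+dE+2\Lambda d^2I,\qquad|E|\le C,\quad|\tr_TE|\le Cd .
\]
Here $B=\beta(1+\Lambda|x|^2)\big(\Pi_N+(\beta-2)Dd\otimes Dd\big)$ vanishes on $T$ and has eigenvalues in $[c,C]$ on $N$. The constants do not depend on $\Lambda$.

As $\dim N=k-1$, we have $\sigma_k(B+X)=\det(B|_N)\tr_TX+O(|X|^2)$. Hence, for large $\Lambda$ and small $\rho$, $D^2w\in\Gamma$ off $\Sigma$ and
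\[
\sigma_k(D^2w)\ge(c\Lambda-C)\,d^{\,k(\beta-2)+2}\ge f .
\]
Indeed, the exponent is $0$ if $k\ge3$. It is $1$ if $k=2$, and then $f\le Cd$. No $C^2$ function touches $w$ from above on $\Sigma$, so $w$ is a viscosity subsolution.

Let $u$ be the solution in $B_\rho$ with $u=w$ on $\partial B_\rho$, obtained as a uniform limit of smooth $k$-convex solutions $u_j$. By comparison, $u\ge w\ge d^\beta$. On the other hand, minimality and \eqref{f1} give
\[
\Delta_\Sigma u_j=\tr_TD^2u_j\ge\lambda_k+\dots+\lambda_n>0 .
\]
By the maximum principle, $u\le0$ on $\Sigma\cap B_\rho$. So $u$ vanishes on $\Sigma$ and grows at least like $d^\beta$ with $\beta<2$. Hence it is not $C^{1,1}$ near any point of $\Sigma\cap B_\rho$.
\end{proof}

\subsection{Remarks}

\begin{itemize}
\item[(i)] Two special cases of Theorem \ref{main} were known. For $k=n$, alternative $(ii)$ says that the graph of $u$ contains a segment through $x_0$. For $k=2$ and $f>0$, alternative $(ii)$ cannot occur, and we recover by a different argument the regularity proved in \cite{LW,CZZ}.
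\item[(ii)] Theorem \ref{main} is not restricted to small zero sets. For example, a solution of $\sigma_k(D^2u)=0$ is locally $C^{1,1}$ unless it is affine on a $k$-leaf.
\item[(iii)] The constants in Theorems \ref{main} and \ref{quad} are obtained by compactness and are not explicit. We also do not know whether, for $k=2$, the leaf in $(ii)$ always contains a piece of a smooth minimal hypersurface. This would remove the covering assumption from Theorem \ref{quad}.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{A42} A. D. Aleksandrov, Smoothness of the convex surface of bounded Gaussian curvature, \emph{Dokl. Akad. Nauk SSSR} 36 (1942), 195--199.

\bibitem{C90} L. A. Caffarelli, A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity, \emph{Ann. of Math.} 131 (1990), 129--134.

\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc., 1995.

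\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, The Dirichlet problem for nonlinear second order elliptic equations III, \emph{Acta Math.} 155 (1985), 261--301.

\bibitem{CZZ} R. Chen, X. Zhou and R. Zhu, Interior $C^{2,\alpha}$ regularity for the quadratic Hessian equation, arXiv:2608.29484.

\bibitem{CW} K.-S. Chou and X.-J. Wang, A variational theory of the Hessian equation, \emph{Comm. Pure Appl. Math.} 54 (2001), 1029--1064.

\bibitem{DS} J. Duval and N. Sibony, Polynomial convexity, rational convexity, and currents, \emph{Duke Math. J.} 79 (1995), 487--513.

\bibitem{G14} B. Guan, Second-order estimates and regularity for fully nonlinear elliptic equations on Riemannian manifolds, \emph{Duke Math. J.} 163 (2014), 1491--1524.

\bibitem{GTW} P. Guan, N. S. Trudinger and X.-J. Wang, On the Dirichlet problem for degenerate Monge-Amp\`ere equations, \emph{Acta Math.} 182 (1999), 87--104.

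\bibitem{HL} F. R. Harvey and H. B. Lawson, Duality of positive currents and plurisubharmonic functions in calibrated geometry, \emph{Amer. J. Math.} 131 (2009), 1211--1239.

\bibitem{H59} E. Heinz, On elliptic Monge-Amp\`ere equations and Weyl's embedding problem, \emph{J. Analyse Math.} 7 (1959), 1--52.

\bibitem{LW} Z. Li and K. Wu, Interior Hessian estimates for the quadratic Hessian equation, arXiv:2608.23233.

\bibitem{Liu} J. Liu, Interior $C^2$ estimate for Monge-Amp\`ere equation in dimension two, arXiv:2007.11297.

\bibitem{M21} C. Mooney, Strict $2$-convexity of convex solutions to the quadratic Hessian equation, \emph{Proc. Amer. Math. Soc.} 149 (2021), 2473--2477.

\bibitem{M25} C. Mooney, Remarks on the quadratic Hessian equation, arXiv:2505.14586.

\bibitem{P} A. V. Pogorelov, \emph{The Minkowski multidimensional problem}, Wiley, 1978.

\bibitem{Ros} S. Rosset, Normalized symmetric functions, Newton's inequalities, and a new set of stronger inequalities, \emph{Amer. Math. Monthly} 96 (1989), 815--819.

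\bibitem{SY} R. Shankar and Y. Yuan, Hessian estimates for the sigma-2 equation in dimension four, \emph{Ann. of Math.} 201 (2025), 489--513.

\bibitem{SUW} W. Sheng, J. Urbas and X.-J. Wang, Interior curvature bounds for a class of curvature equations, \emph{Duke Math. J.} 123 (2004), 235--264.

\bibitem{Sz} G. Sz\'ekelyhidi, Fully non-linear elliptic equations on compact Hermitian manifolds, \emph{J. Differential Geom.} 109 (2018), 337--378.

\bibitem{T97} N. S. Trudinger, Weak solutions of Hessian equations, \emph{Comm. Partial Differential Equations} 22 (1997), 1251--1261.

\bibitem{U90} J. Urbas, On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations, \emph{Indiana Univ. Math. J.} 39 (1990), 355--382.

\bibitem{W09} X.-J. Wang, The $k$-Hessian equation, in \emph{Geometric analysis and PDEs}, Lecture Notes in Math. 1977, Springer, 2009, 177--252.

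\bibitem{WY} M. Warren and Y. Yuan, Hessian estimates for the sigma-2 equation in dimension 3, \emph{Comm. Pure Appl. Math.} 62 (2009), 305--321.

\bibitem{Wh} B. White, Controlling area blow-up in minimal or bounded mean curvature varieties, \emph{J. Differential Geom.} 102 (2016), 501--535.

\end{thebibliography}

\end{document}
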